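\documentclass[oneside,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Quantum unique ergodicity at all scales on $\PGL_2(\Q_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be a principal series newvector of conductor $p^{2N}$ on a compact congruence quotient of $\PGL_2(\Q_p)$, viewed as a function on paths of length $2N$ in a fixed regular graph. We prove that, as $N\to\infty$, its mass equidistributes in total variation on paths of length $2n$ if and only if $N-n\to\infty$, and we give a rate. We do not assume that $\varphi$ is a Hecke eigenfunction. Nelson proved equidistribution for Hecke eigenfunctions and fixed $n$, without a rate.

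The proof uses no measure classification. It combines a multiplicity bound obtained from $p$-adic slopes, following Liu--Wan--Xiao; a non-concentration estimate based on the positivity of Hecke operators and the large sieve; and a fourth moment calculation for sums of microlocal lifts.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Fix a prime $p$, and set $G:=\PGL_2(\Q_p)$ and $K:=\PGL_2(\Z_p)$. Let $\Gamma$ be a cocompact lattice in $G$, and give $\X:=\Gamma\backslash G$ its invariant probability measure $\vol$. In this subsection, $\Gamma$ is the image of $R[1/p]^\times$, where $R$ is a maximal order in a definite quaternion algebra over $\Q$ that is split at $p$.

For an interval of integers $I=m..m'$, of length $|I|:=m'-m$, let $K_I$ be the image in $G$ of
\[
\begin{bmatrix}\Z_p&p^{-m}\Z_p\\ p^{m'}\Z_p&\Z_p\end{bmatrix}^\times,
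\]
and put $\Y_I:=\X/K_I$. When $\Gamma$ is torsion-free, $\Y:=\X/K$ is a finite $(p+1)$-regular multigraph. The set $\Y_I$ then consists of its non-backtracking paths $x_I=(x_m\to\dots\to x_{m'})$, and $\vol$ is the normalized counting measure. We identify subsets of $\Y_I$, and functions on it, with their pullbacks to $\X$.

\begin{definition}
A \emph{newvector of support $I$} is a function $\varphi$ on $\Y_I$ that generates an irreducible infinite-dimensional representation of $G$ and is orthogonal to all functions on $\Y_J$ for $J\subsetneq I$. It \emph{belongs to the principal series} if that representation does.
\end{definition}

For an $L^2$-normalized function $\varphi$, write $\mu_\varphi(E):=\int_E|\varphi|^2$ and
\[
\Delta_n(\varphi):=\max_{E\subseteq\Y_{-n..n}}|\mu_\varphi(E)-\vol(E)|.
\]
The following is a $p$-adic counterpart of Lindenstrauss's theorem \cite{Lin}.

\begin{theorem}[Nelson \cite{Nel}]\label{thm:nelson}
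Let $\varphi_N$ be $L^2$-normalized newvectors of support $-N..N$ in the principal series, with $N\to\infty$. Assume that they are eigenfunctions of the Hecke operators $T_\ell$ for all $\ell\ne p$. Then $\Delta_n(\varphi_N)\to0$ for each fixed $n$.
\end{theorem}

Three questions remain after this theorem. The first, raised in \cite[\S1.6]{Nel}, is whether the Hecke assumption can be dropped; this is the analogue of the original conjecture of Rudnick--Sarnak \cite{RS}. The second is to find a rate, which measure classification does not supply. The third is how quickly $n$ may grow. The function $\varphi_N$ oscillates at the scale $n=N$, which plays the role of the Planck scale.

We recall what is known for hyperbolic surfaces. On compact congruence surfaces, Brooks--Lindenstrauss \cite{BL} reduced the Hecke assumption to a single operator. Logarithmic rates are available in the presence of a cusp, where one has Fourier expansions: see \cite{HS,NPS} for holomorphic forms and Zenz \cite{Zenz} for Maass forms on the modular surface. Humphries \cite{Hum} deduced from the Lindel\"of hypothesis that Hecke--Maass forms equidistribute in almost every ball whose radius exceeds the Planck scale by a small power. Humphries--Khan \cite{HK} proved this unconditionally for dihedral forms.

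We answer all three questions in the setting of Theorem \ref{thm:nelson}.

\begin{theorem}[Main result]\label{thm:main}
Let $\varphi_N$ be any $L^2$-normalized newvectors of support $-N..N$ in the principal series, with $N\to\infty$, and let $0\le n_N\le N$. Then
\[
\Delta_{n_N}(\varphi_N)\to0\quad\text{if and only if}\quad N-n_N\to\infty.
\]
\end{theorem}

\subsection{Main results; general form}\label{sec:general}
Let $F$ be a totally real field with a prime $\mathfrak p$ such that $F_{\mathfrak p}=\Q_p$. Let $B$ be a totally definite quaternion algebra over $F$, split at $\mathfrak p$, and put $\mathbf G:=PB^\times$. Let $U$ be a compact open subgroup of the finite adelic points of $\mathbf G$ away from $\mathfrak p$. We call a lattice in $G$ a \emph{congruence lattice} if it contains $\mathbf G(F)\cap U$ for some such data. Implied constants may depend on $p$ and $\Gamma$ throughout.

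\begin{theorem}[Equidistribution of newvectors]\label{thm:general}
Theorem \ref{thm:main} holds for every congruence lattice. Moreover, let $N\ge2$, put
\[
\kappa:=N^{-1/2}(\log N)^{5/2},
\]
and let $\varphi$ be an $L^2$-normalized newvector of support $-N..N$ in the principal series. Then
\begin{equation}\label{eq:rate}
\Delta_n(\varphi)\ll\kappa^{1/2}+p^{-(N-n)/2}\qquad(0\le n\le N),
\end{equation}
and every $E\subseteq\Y_{-N..N}$ satisfies
\begin{equation}\label{eq:deloc}
\mu_\varphi(E)\ll\vol(E)^{1/2}+\kappa.
\end{equation}
\end{theorem}

Thus equidistribution fails at the scale $n=N$, but even there a set carrying half the mass must contain a positive proportion of all paths.

\subsection{Multiplicities}
Hecke operators do occur in the proof. The next result shows that $\varphi$ is a sum of boundedly many Hecke eigenfunctions.

\begin{theorem}[Bounded multiplicity]\label{thm:mult}
Let $\Gamma$ be any cocompact lattice in $G$. A unitary principal series representation of conductor $p^{2N}$, with $N\ge5$, occurs in $L^2(\X)$ at most $p(p+1)^2|\Y|$ times.
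\end{theorem}

For quaternion algebras over $\Q$, a bound of this kind follows from the slope estimates of Liu--Wan--Xiao \cite[Cor.~1.8]{LWX}, which build on \cite{WXZ}. We adapt their method to general lattices. Their comparison with forms of higher weight is replaced here by Hermite interpolation.

\subsection{Outline of the proof}
A newvector is a sum of about $p^{N/2}$ translates of one of the microlocal lifts $\psi$ introduced in \cite{Nel}. The measure $\mu_\psi$ is stationary on paths of length about $N$.

As in Bourgain--Lindenstrauss \cite{BoL}, we use Hecke operators to show that $\mu_\psi$ gives little mass to certain thin sets, though by a different argument. The local $L^2$-norm $f$ of a Hecke eigenfunction satisfies $f\le\mathcal Tf$ for a suitable average $\mathcal T$ of Hecke operators. By the large sieve, $\mathcal T$ is negligible outside a small number of automorphic representations. By the uniqueness of newvectors, no function on paths in one of these representations can concentrate on a set that is thin at both ends of the path.

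Stationarity then shows that $|\psi|^2$ is close to $1$ in a negative Sobolev norm, once a set of small mass is removed. We pass from $\psi$ to $\varphi$ by $p$-adic versions of the arguments of Fefferman \cite{Fef} and C\'ordoba \cite{Cor} for functions with Fourier support near a circle.

\subsection{Further remarks}

\begin{remark}
Without a Hecke assumption, the restriction to the principal series is necessary. Let $p$ be odd and $\Gamma$ torsion-free. Take a twist-minimal supercuspidal representation of conductor $p^{2N}$. It is compactly induced from a representation of $K$ that contains the newvector $v$ of support $-N..N$ \cite[Thm.~3.6]{LW}. By Frobenius reciprocity, the function that equals $\langle kv,v\rangle$ at $\Gamma k$ and vanishes off $\Gamma K$ is a newvector. All of its mass lies over one vertex of $\Y$.
\end{remark}

\begin{remark}
We do not treat supercuspidal Hecke eigenfunctions, which are included in the conjecture of \cite[\S1.1]{Nel}. The rate in \eqref{eq:rate} is far from the power of $p^{-N}$ predicted there. Nor do we prove equidistribution for non-congruence lattices. The congruence hypothesis enters only through Proposition \ref{prop:noncon}.
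\end{remark}

\subsection*{Organization of this paper}
After the preliminaries in \S\ref{sec:prelim}, we prove Theorem \ref{thm:mult} in \S\ref{sec:mult} and the non-concentration estimate in \S\ref{sec:noncon}. We apply the latter to microlocal lifts in \S\ref{sec:entropy}. The fourth moment calculation occupies \S\ref{sec:local}, and Theorem \ref{thm:general} is proved in \S\ref{sec:completion}.

\section{Representation-theoretic preliminaries}\label{sec:prelim}

\subsection{Notation}
Let $\nu$ be the valuation on $\Q_p$, and put
\[
n(x):=\mat1x01,\qquad n'(x):=\mat10x1,\qquad a(y):=\mat y001.
\]
The group $G$ acts on functions by right translation. For $j\ge1$, let $K(j)\le K$ be the principal congruence subgroup of level $p^j$, and let $\E_j$ denote averaging over $K(j)$. Averaging over $K_I$ is the conditional expectation $\E(\,\cdot\mid x_I)$. On $a(\Z_p^\times)$-invariant functions, $\E_j=\E(\,\cdot\mid x_{-j..j})$.

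Theorem \ref{thm:general} for $\Gamma$ follows from the same theorem for a subgroup of finite index. Except in \S\ref{sec:mult}, we therefore assume that $\Gamma=\mathbf G(F)\cap U$ is torsion-free and that $U$ is a product of local groups.

Under $\vol$, the edges of a path then form a stationary Markov chain, the non-backtracking walk. It is irreducible because $\Y$ is connected and of degree at least $3$. If $|I|\ge1$, the parts of the path before and after $I$ are independent given $x_I$, and
\begin{equation}\label{eq:trivial}
\E(\rho\mid x_J)\le p^{|J|-|I|}\,\E(\rho\mid x_I)\qquad(\rho\ge0,\ J\supseteq I).
\end{equation}

\subsection{Newvector theory}
Let $\sigma$ be an irreducible generic representation of $G$, of conductor $p^c$. By Casselman \cite{Cas}, the space $\sigma^{K_I}$ is zero if $|I|<c$ and is the line of newvectors of support $I$ if $|I|=c$. If $|I|>c$, it is the direct sum of these lines over the subintervals of length $c$.

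\begin{lemma}\label{lem:new}
Let $\phi$ be a newvector on $\X$ of support $k..k'$, and let $1\le j\le(k'-k)/3$. Then $\E(|\phi|^2\mid x_{k+j..k'})$ and $\E(|\phi|^2\mid x_{k..k'-j})$ are functions of $x_{k+j..k'-j}$.
\end{lemma}

\begin{proof}
Put $I:=k+j..k'-j$ and $A:=\Z/p^j$. Since $|I|\ge j$, the map
\[
\mat abcd\mapsto(p^{k+j}b/d,\ p^{j-k'}c/a,\ a/d)
\]
is a homomorphism from $K_I$ onto $A^2\rtimes A^\times$, where $u\in A^\times$ acts by $(u,u^{-1})$. The preimage of $A^\times$ is $K_{k..k'}$.

Decompose $\phi=\sum\phi_{\xi,\eta}$ under the characters of $A^2$. The sum over any one $A^\times$-orbit is $K_{k..k'}$-invariant. By the uniqueness of the newvector, only one orbit $\{(u\xi_0,u^{-1}\eta_0)\}$ occurs. Both $\xi_0$ and $\eta_0$ are units, since otherwise $\phi$ would be invariant under $K_{k+1..k'}$ or $K_{k..k'-1}$.

Hence the nonzero components have distinct $\xi$, and also distinct $\eta$. Averaging $|\phi|^2$ over either factor of $A^2$ gives $\sum|\phi_{\xi,\eta}|^2$, which is $K_I$-invariant.
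\end{proof}

\subsection{Principal series and microlocal lifts}\label{sec:ps}
Let $\pi$ be a unitary principal series representation of conductor $p^{2N}$, with $N\ge5$. Then $\pi=\omega^{-1}\boxplus\omega$ for a unitary character $\omega$ of conductor $p^N$. The character $\omega^2$ has conductor $p^M$, where $M:=N-\nu(2)$. In the line model, $\pi\subseteq L^2(\Q_p)$ and $g=\mat abcd$ acts by
\begin{equation}\label{eq:model}
gf(x)=\omega\Big(\frac{(bx+d)^2}{\det g}\Big)\frac{|\det g|^{1/2}}{|bx+d|}\,f\Big(\frac{ax+c}{bx+d}\Big).
\end{equation}
The newvector of support $-N..N$ is a multiple of $\omega1_{\Z_p^\times}$.

Given an equivariant isometry $\pi\to L^2(\X)$, let $\psi^{(t)}$ be the image of $p^{t/2}1_{p^t\Z_p}$. These unit vectors are the \emph{microlocal lifts} of \cite{Nel}. By \eqref{eq:model}, the group $K_{t-M..t}$ acts on $\psi^{(t)}$ by the character
\[
\vartheta(g):=\omega(d^2/\det g),
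\]
and
\begin{equation}\label{eq:refine}
a(p)\psi^{(t+1)}=\omega(p)^{-1}\psi^{(t)},\qquad
\psi^{(t)}=p^{-1/2}\sum_{y\in p^t\Z_p/p^{t+1}\Z_p}n'(y)\psi^{(t+1)}.
\end{equation}
For $b\in p^{M-t-1}\Z_p$, the element $n(b)$ multiplies the summand indexed by $y$ by $\omega^2(1-by)$. These $p$ characters of $b$ are distinct. Taking $t=M-1$, we get
\begin{equation}\label{eq:U}
\mathcal U\psi^{(M)}=p^{1/2}\omega(p)^{-1}\psi^{(M)},\qquad \mathcal U:=\sum_{x=0}^{p-1}n(x)a(p).
\end{equation}

It also follows that $|\psi^{(t)}|^2$ and its shift $|\psi^{(t+1)}|^2$ have the same conditional expectation given $x_{t-M+1..t}$. Thus $\mu_{\psi^{(t)}}$ is \emph{stationary}: the law of $x_I$, for $I\subseteq t-M..t$, depends only on $|I|$.

\section{Multiplicities}\label{sec:mult}
In this section we prove Theorem \ref{thm:mult}. Fix a field isomorphism $\mathbb C\cong\mathbb C_p$, and put
\[
\chi:=\omega^{-2},\qquad\varpi:=\chi(\exp(p^2))-1.
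\]
Let $v$ be the valuation on $\mathbb C_p$ with $v(\varpi)=1$. Since $1+\varpi$ has order $p^{M-2}$ and $M\ge4$, we have $v(p)>1$. Congruences with no stated modulus are modulo the maximal ideal. We write the Mahler expansion of a continuous function on $\Z_p$ as $f(z)=\sum_m[f]_m\binom zm$.

\subsection{Mahler coefficients}
The divisibilities below are of the type proved in \cite[\S3]{LWX}. We also need the leading terms.

\begin{lemma}\label{lem:mahler}
Let $\gamma\in\Z_p$. Let $\delta(z)=c+upz+\cdots$ lie in $\Z_p[[pz]]$, with $u$ a unit. Suppose that $A_n:=\varpi^{-\lfloor n/p\rfloor}[f]_n$ is integral and tends to $0$. Then
\[
\varpi^{-m}\big[\chi(1+p^2\gamma z)f(\delta(z))\big]_m\equiv\sum_{j\le m}\binom mj\gamma^{m-j}u^j\sum_{r=0}^{p-1}A_{pj+r}\binom cr,
\]
and in particular the left side is integral.
\end{lemma}

\begin{proof}
A $\Z_p$-valued function has Mahler coefficients in $\Z_p$. Also $[z^i]_m$ lies in $m!\,\Z$, vanishes for $i<m$, and equals $m!$ for $i=m$.

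Write $\chi(1+p^2\gamma z)=\sum_n\varpi^n\binom{\ell(z)}n$, where
\[
\ell(z):=p^{-2}\log(1+p^2\gamma z)=\gamma z+\cdots\in z\Z_p[[pz]].
\]
For $i\ge n$, the coefficient of $z^i$ in $n!\binom\ell n$ is divisible by $p^{i-n}$, and for $i=n$ it is $\gamma^n$ modulo $p$. Hence $[\binom\ell n]_m$ is divisible by $p^{m-n}$ for $m\ge n$, and is $\gamma^n$ modulo $p$ for $m=n$. As $v(p)>1$, we obtain
\begin{equation}\label{eq:mahler1}
\varpi^{-m}[\chi(1+p^2\gamma z)]_m\equiv\gamma^m.
\end{equation}

Next let $n=pk+r$ with $0\le r<p$, and write $n!\binom\delta n=\sum b_i(pz)^i$ with $b_i\in\Z_p$. As a series in $pz$, this reduces modulo $p$ to $(\delta^p-\delta)^k\prod_{i<r}(\delta-i)$. So $b_k\equiv(-u)^kr!\binom cr$. By Wilson's theorem, $n!/(p^kk!)\equiv(-1)^kr!$. Hence $[\binom\delta n]_m$ is divisible by $p^{m-k}$ for $m\ge k$, and is $u^k\binom cr$ modulo $p$ for $m=k$. This gives
\begin{equation}\label{eq:mahler2}
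\varpi^{-j}[f\circ\delta]_j\equiv u^j\sum_{r<p}A_{pj+r}\binom cr.
\end{equation}

Finally, $\binom zi\binom zj-\binom{i+j}j\binom z{i+j}$ is an integral combination of binomial coefficients of lower degree. We conclude by multiplying the expansions in \eqref{eq:mahler1} and \eqref{eq:mahler2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mult}}
By \eqref{eq:U}, it is enough to bound the dimension of the space of $(K_{0..M},\vartheta)$-equivariant functions $\psi$ with $\mathcal U\psi=\alpha\psi$, for a given $\alpha\ne0$. Choose representatives $g_i$ for $\Gamma\backslash G/K_{0..2}$. There are at most $p(p+1)|\Y|$ of them. Put $f_i(z):=\psi(g_in'(p^2z))$. These functions determine $\psi$, because
\begin{equation}\label{eq:first-column}
\psi(g_ih)=\omega(\det h)\chi(a)f_i(c/a)\qquad\text{for }h=\mat ab{p^2c}d\in K_{0..2}.
\end{equation}

Fix $i$. For each $0\le x<p$, choose $j=j(x)$ and $h$ as in \eqref{eq:first-column} such that $g_in(x)a(p)\in\Gamma g_jh$. The identity
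\[
n'(p^2z)n(x)a(p)=n(x)a(p)\mat{1-p^2xz}{-px^2z}{p^3z}{1+p^2xz}
\]
and \eqref{eq:first-column} give
\begin{equation}\label{eq:eigen}
\alpha f_i(z)=\sum_{x=0}^{p-1}\epsilon_x\,\chi(1+p^2\gamma_xz)\,f_{j(x)}(\delta_x(z)),
\end{equation}
where $\epsilon_x$ is a root of unity and
\[
\gamma_x=-x+pb/a,\qquad\delta_x(z)=\frac{c+(d-pcx)pz}{a(1+p^2\gamma_xz)}.
\]
The $\gamma_x$ are distinct modulo $p$, and each $\delta_x$ has the form required in Lemma \ref{lem:mahler}.

Given $j$ and $c_0\in\Z_p$, we can choose $i$, $x$ and $h$ so that $j(x)=j$ and $\delta_x(0)\equiv c_0$. Indeed, choose $i$ with $g_jn'(p^2c_0)a(p)^{-1}\in\Gamma g_iK_{0..2}$, and use that $K_{0..2}\,a(p)=\bigcup_xn(x)a(p)K_{0..3}$.

Now suppose $\psi\ne0$. Each $f_i$ is periodic modulo $p^{M-2}$, so it is a finite combination of the functions $(1+\varpi)^{lz}$ with $l\in\Z$. Thus $v([f_i]_n)-n$ is bounded below. After scaling $\psi$, we may assume that
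\begin{equation}\label{eq:normalize}
v([f_i]_n)\ge\lfloor n/p\rfloor\quad\text{for all }i,n,
\end{equation}
with equality in at least one case. Let $n$ be the largest index for which equality occurs, say for $f_j$, and put $k:=\lfloor n/p\rfloor$. By Lemma \ref{lem:mahler} and \eqref{eq:eigen},
\begin{equation}\label{eq:lower}
v(\alpha)+v([f_i]_m)\ge m\quad\text{for all }i,m.
\end{equation}

We claim that equality holds in \eqref{eq:lower} for some $i$ and some $m<p(k+1)$. Form the coefficients $A_{pk+r}$ of $f_j$, choose $c_0$ with $\sum_{r<p}A_{pk+r}\binom{c_0}r\not\equiv0$, and choose $i$ as above. The reduction of $\varpi^{-m}\alpha[f_i]_m$ is then a nontrivial linear combination of the sequences
\[
m\mapsto\binom ml\gamma^{m-l}\qquad(\gamma\in\mathbb F_p,\ 0\le l\le k).
\]
These are linearly independent on $0\le m<p(k+1)$, since a nonzero polynomial of degree less than $p(k+1)$ cannot vanish to order $k+1$ at every point of $\mathbb F_p$. This proves the claim.

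Apply \eqref{eq:lower} to $[f_j]_n$, and combine the claim with \eqref{eq:normalize}. We find that
\[
n-\lfloor n/p\rfloor\le v(\alpha)\le(p-1)(\lfloor n/p\rfloor+1).
\]
For a given $\alpha$, at most $p+1$ integers $n$ satisfy these inequalities. We have shown that the coefficients $[f_i]_n$ with such $n$ cannot all vanish. The eigenspace therefore has dimension at most $(p+1)\cdot p(p+1)|\Y|$.\qed

\section{Non-concentration}\label{sec:noncon}
From now on, $N$ is large and $H:=\sqrt{N\log N}$.

\begin{proposition}[Sets thin at both ends]\label{prop:noncon}
There is a constant $C_0$ with the following property. Let $I=m..m'$ and $1\le w\le|I|$, with $|I|+2w\le N$. Let $E_-\subseteq\Y_{m-w..m'}$ and $E_+\subseteq\Y_{m..m'+w}$ satisfy
\[
\E(1_{E_\pm}\mid x_I)\le e^{-C_0H}.
\]
If $\psi$ is $L^2$-normalized and generates a principal series representation of conductor $p^{2N}$, then $\mu_\psi(E_-\cap E_+)\ll N^{-10}$.
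\end{proposition}

\subsection{Hecke operators}
The space $\widetilde\X:=\mathbf G(F)\backslash\mathbf G(\mathbb A_{F,f})/U$ is a finite disjoint union of compact quotients of $G$, one of which is $\X$. Its smooth functions decompose as $\bigoplus\Pi^U$, where $\Pi$ runs over the automorphic representations trivial at infinity.

Fix a finite set $S$ of places. We include $\mathfrak p$, the infinite places, the primes of norm less than $100$, and all primes at which $B$ ramifies or $U$ is not hyperspecial. There are $O(1)$ quadratic characters unramified outside $S$, and so $O(1)$ one-dimensional $\Pi$. We use the following facts about the other $\Pi$.
\begin{itemize}
\item They correspond injectively to cuspidal representations of $\PGL_2$ of parallel weight $2$ \cite{JL}, and these are tempered at every place \cite{Bla}.
\item The adjoint lift $\ad\Pi$ is either cuspidal on $\GL_3$ or of the form $\eta\boxplus\Theta$, with $\eta$ a nontrivial quadratic character \cite{GJ}. In the second case $\Theta$ has central character $\eta$, and it is cuspidal on $\GL_2$ because it is a discrete series at infinity.
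\item The lift $\ad\Pi$ determines $\Pi$ up to a twist \cite[Thm.~4.1.2]{Ram}, which must be quadratic and unramified outside $S$.
\end{itemize}

For $\q\notin S$, let $T_\q$ and $T_{\q^2}$ be the unitarily normalized Hecke operators. They have nonnegative kernels, commute with $G$, and act on $\Pi^U$ by $\lambda_\Pi(\q)$ and $\lambda_\Pi(\q^2)=\lambda_\Pi(\q)^2-1$. In particular,
\begin{equation}\label{eq:hecke}
|\lambda_\Pi(\q)|+|\lambda_\Pi(\q^2)|\ge1.
\end{equation}
Let $\mathcal P$ be the set of primes $\q\notin S$ of norm at most $e^H$, and put
\[
\mathcal T:=\frac1{|\mathcal P|}\sum_{\q\in\mathcal P}(T_\q+T_{\q^2}).
\]
This operator has norm $O(e^H)$. Call $\Pi$ \emph{exceptional} if its $\mathcal T$-eigenvalue has modulus at least $N^{-5}$.

\begin{lemma}\label{lem:sieve}
If $|J|\le N$, then at most $e^{O(H)}$ exceptional $\Pi$ have a nonzero $UK_J$-fixed vector.
\end{lemma}

\begin{proof}
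We follow Linnik's method, in the automorphic form due to Duke--Kowalski \cite{DK}. The $\Pi$ in question have conductor $e^{O(N)}$, and there are $e^{O(N)}$ of them. By the prime ideal theorem, each $\eta$ as above has mean $o(N^{-6})$ on $\mathcal P$. Also $\lambda_\Pi(\q^2)=\lambda_{\ad\Pi}(\q)$. By the facts just listed, it suffices to show the following.

Let $\mathcal F$ be a set of $e^{O(N)}$ tempered cuspidal representations of $\GL_d$, where $d\in\{2,3\}$. Assume that they are unramified outside $S$, with analytic conductor $e^{O(N)}$ and central character of finite order. Then for all but $e^{O(H)}$ elements $\sigma\in\mathcal F$, the mean of $\lambda_\sigma(\q)$ on $\mathcal P$ has modulus less than $N^{-6}$.

Extend $\lambda_\sigma(\q)$ to a completely multiplicative function $\lambda_\sigma^*$ on ideals $\n$ prime to $S$, and write $|\n|$ for the norm. The Dirichlet series of $\lambda_\sigma^*\overline{\lambda_{\sigma'}^*}$ is $L^S(s,\sigma\times\tilde\sigma')$ times a function that is holomorphic and uniformly bounded for $\Re s\ge3/4$. If $\sigma\ne\sigma'$, this $L$-function is entire. A contour shift and the convexity bound (see \cite[Ch.~5]{IK}) give
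\[
\sum_\n\lambda_\sigma^*(\n)\overline{\lambda_{\sigma'}^*(\n)}\,e^{-|\n|/X}\ll X^{3/4}e^{O(N)}.
\]
If $\sigma=\sigma'$, the sum is $O(X(\log X)^9)$, because $|\lambda_\sigma(\q)|\le3$. By duality, there is a constant $C$ such that
\[
\sum_{\sigma\in\mathcal F}\Big|\sum_{|\n|\le X}a_\n\lambda_\sigma^*(\n)\Big|^2\ll X(\log X)^9\sum|a_\n|^2\qquad(X\ge e^{CN}).
\]

Apply this to $(\sum_{\mathcal P}\lambda_\sigma(\q))^k$, with $k:=\lceil CN/H\rceil$ and $X:=e^{kH}$. Here $\sum|a_\n|^2\le k!\,|\mathcal P|^k$ and $|\mathcal P|\gg e^H/H$. The number of $\sigma$ to be excluded is therefore
\[
\ll N^{12k}X(\log X)^9k!\,|\mathcal P|^{-k}=N^{O(k)}=e^{O(H)}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:noncon}}
Put $J:=m-w..m'+w$, $E:=E_-\cap E_+$ and $\varepsilon:=e^{-C_0H}$.

First let $\phi$ be a newvector on $\X$ of support $k..k'\subseteq J$. We claim that $\|1_E\phi\|^2\le\varepsilon\|\phi\|^2$. By symmetry, assume that $j:=k'-m'\le m-k$.

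If $j\le0$, then $|\phi|^2$ depends only on the path up to time $m'$. If $j>0$, then $3j\le k'-k$ and $k+j\le m$. In this case Lemma \ref{lem:new} and the Markov property show that $\E(|\phi|^2\mid x_{k+j..m'+w})$ depends only on the path up to time $m'$. Given that part of the path, $E_+$ has probability at most $\varepsilon$. The claim follows in both cases.

Next let $\phi\in\Pi^{UK_J}$, with $\Pi$ infinite-dimensional. Write $\phi=\sum\phi_k$ as a sum of $O(N)$ newvectors with distinct supports. In the Kirillov model, the newvector has Mellin transform $L(1/2+i\tau,\Pi_{\mathfrak p})$, whose modulus is $\asymp1$ for real $\tau$. Hence $\sum\|\phi_k\|^2\asymp\|\phi\|^2$, and
\begin{equation}\label{eq:one-rep}
\|1_E\phi\|^2\ll N\varepsilon\|\phi\|^2.
\end{equation}
This also holds for one-dimensional $\Pi$, because $\vol(E)\le\varepsilon$.

Now let $\phi$ be any unit vector in any $\Pi^U$, and put
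\[
f(g):=\Big(\int_{K_J}|\phi(gk)|^2\,dk\Big)^{1/2},
\]
where $dk$ has total mass one. Minkowski's inequality gives $|\lambda_\Pi(\q^i)|f\le T_{\q^i}f$ for $i=1,2$. By \eqref{eq:hecke}, we have $f\le\mathcal Tf$ pointwise.

The function $f$ is a $K_J$-invariant unit vector. We expand it spectrally and apply \eqref{eq:one-rep} to its exceptional components. By Lemma \ref{lem:sieve},
\[
\|1_E\phi\|=\|1_Ef\|\le\|1_E\mathcal Tf\|\le N^{-5}+e^{O(H)}\varepsilon^{1/2}\ll N^{-5},
\]
provided that $C_0$ is large enough.

Finally, extend $\psi$ by zero to $\widetilde\X$. By Theorem \ref{thm:mult}, applied to each component of $\widetilde\X$, it is an orthogonal sum of $O(1)$ vectors, each lying in some $\Pi^U$. The triangle inequality completes the proof.\qed

\section{Entropy of microlocal lifts}\label{sec:entropy}
With notation as in \S\ref{sec:ps}, put
\[
t:=\lceil N/2\rceil,\qquad I_0:=t-M..t,\qquad\psi:=\psi^{(t)},\qquad\rho:=|\psi|^2.
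\]
The interval $I_0$ contains $2-t..t$ and is contained in $-t..t$. Write $\rho_I:=\E(\rho\mid x_I)$. For $I\subseteq I_0$, stationarity shows that the relative entropy $\int\rho_I\log\rho_I$ depends only on $|I|$. We denote it by $D(|I|)$.

\begin{lemma}\label{lem:entropy}
For $1\le l\le N/2$, we have $D(l)\ll l(H+l)(\log N)/N$.
\end{lemma}

\begin{proof}
For $I\subseteq I_0$, put
\[
\Sigma(I):=\sum_{k:\ k-l..k+1\subseteq I}\log\frac{\rho_{k-l..k+1}}{\rho_{k-l..k}},\qquad\Sigma^*(I):=\max_{J\subseteq I}\Sigma(J).
\]
A term with zero numerator is taken to be $-\infty$. Each term is at most $\log p$, by \eqref{eq:trivial}. Conditioning one step at a time gives $\int e^{\Sigma(I)}\le1$, and so $\vol\{\Sigma^*(I)>s\}\ll N^2e^{-s}$. The same bound holds conditionally on the path before $I$, or after $I$. Indeed, this amounts to conditioning on one edge, and each edge has probability $\gg1$.

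For $|I|\ge3$, let $I_-$ and $I_+$ be the initial and final subintervals of length $\lfloor|I|/3\rfloor$. By Proposition \ref{prop:noncon}, outside a set of $\mu_\psi$-measure $O(N^{-8})$ we have
\[
\min(\Sigma^*(I_-),\Sigma^*(I_+))\le(C_0+1)H\quad\text{for all such }I.
\]
Removing the end that attains the minimum lowers $\Sigma^*(I)$ by $O(H+l)$. After $O(\log N)$ removals, $I_0$ has bounded length. Thus $\Sigma(I_0)\le O((H+l)\log N)$ outside the set just mentioned, while $\Sigma(I_0)\le N\log p$ everywhere.

The $\mu_\psi$-mean of $\Sigma(I_0)$ is $(M-l)(D(l+1)-D(l))$. Hence
\[
D(l+1)-D(l)\ll(H+l)(\log N)/N.
\]

It remains to show that $D(1)\ll D(2)-D(1)$. Let $\lambda$ be the law of one edge under $\mu_\psi$, and let $P$ be the transition matrix of the non-backtracking walk. The difference $D(2)-D(1)$ is the relative entropy of the law of two consecutive edges with respect to the law obtained from $\lambda$ and $P$. Projecting to the second edge and using Pinsker's inequality gives $\|\lambda-\lambda P\|_1^2\ll D(2)-D(1)$. Since $P$ is a fixed irreducible matrix,
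\[
D(1)\ll\|\lambda-\vol\|_1^2\ll\|\lambda-\lambda P\|_1^2.\qedhere
\]
\end{proof}

Define a negative Sobolev norm by
\[
\|w\|_*^2:=\sum_{j\ge1}p^{-j}\|\E_jw\|_2^2.
\]

\begin{proposition}\label{prop:good}
There is a $K_{I_0}$-invariant set $\mathcal G\subseteq\X$ such that
\[
\mu_\psi(\X\setminus\mathcal G)\ll\kappa,\qquad\|1_{\mathcal G}\rho-1\|_*^2\ll\kappa.
\]
\end{proposition}

\begin{proof}
Write $\rho_j:=\E_j\rho=\rho_{-j..j}$. Let $j_0:=\lceil C_1H\log N\rceil$, where $C_1$ is a large constant. Put
\[
B_j:=2p^{j/2}\quad(j\le j_0),\qquad B_j:=p^{j-j_0/4}\quad(j>j_0),
\]
and let $\mathcal G$ be the set on which $\rho_j\le B_j$ for all $1\le j\le t-2$.

The function $x\log x-x+1$ is nonnegative, and it is $\gg jx$ for $x>2p^{j/4}$. For $j\le j_0$, Lemma \ref{lem:entropy} therefore gives
\[
\mu_\psi\{\rho_j>2p^{j/4}\}\ll D(2j)/j\ll(H+j)(\log N)/N.
\]
Sum this over the terms up to $j_0$ of the sequence that starts at $1$ and continues by $j\mapsto\lfloor9j/8\rfloor+1$. The total is $O(H(\log N)^2/N)=O(\kappa)$. Outside these sets, \eqref{eq:trivial} gives $\rho_j\le B_j$ for every $j\le j_0$.

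For $j_0\le i<j\le\min(2i,t-2)$, apply Proposition \ref{prop:noncon} with $I=-i..i$ and
\[
E_-:=\{\rho_{-j..i}>e^{C_0H}\rho_i\},\qquad E_+:=\{\rho_{-i..j}>e^{C_0H}\rho_i\}.
\]
Its hypothesis holds by Markov's inequality. Off $E_-\cap E_+$, the bound \eqref{eq:trivial} gives
\[
\rho_j\le e^{C_0H}p^{j-i}\rho_i.
\]
This holds for all such pairs outside a set of $\mu_\psi$-measure $O(N^{-8})$. Starting from $\rho_{j_0}\le B_{j_0}$ and using it $O(\log N)$ times, we obtain $\rho_j\le B_j$ for $j_0<j\le t-2$, if $C_1$ is large enough. This proves the first assertion.

Put $\rho'_j:=\E_j(1_{\mathcal G}\rho)$. Then $\rho'_j\le B_j$ for $j\le t-2$, and $\rho'_j\ll B_t$ for all $j$ by \eqref{eq:trivial}. For $j\le j_0$ we have
\[
\|\rho_j'-1\|_2^2\ll B_j\big\|\sqrt{\smash[b]{\rho_j'}}-1\big\|_2^2\ll B_j\big(D(2j)+\|\rho_j-\rho_j'\|_1\big)\ll jp^{j/2}\kappa.
\]
Here we used that relative entropy dominates the squared Hellinger distance. These terms contribute $O(\kappa)$ to $\|1_{\mathcal G}\rho-1\|_*^2$. The terms with $j>j_0$ contribute $O(Np^{-j_0/4})$, because $\|\rho_j'-1\|_2^2\le1+\sup\rho_j'$.
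\end{proof}

\section{Local study of sums of microlocal lifts}\label{sec:local}
In this section, $\psi$ denotes \emph{any} $(K_{I_0},\vartheta)$-equivariant function on $\X$, and $\rho:=|\psi|^2$. We will apply the results to a microlocal lift multiplied by $1_{\mathcal G}$.

For $s\in p^2\Z_p$, put
\[
r(s):=\mat1ss1,\qquad\psi_s:=r(s)\psi.
\]
In $G$ we have $r(s)r(s')=r((s+s')/(1+ss'))$. These elements thus form a group with Haar measure $ds$, and the cosets of $r(p^i\Z_p)$ are the residue classes of $s$ modulo $p^i$. The function $\psi_s$ depends only on $s$ modulo $p^t$.

For $2\le e\le i\le t-5$, define
\[
Q_{e,i}(\psi):=p^{e-t}\sum_{A\in p^e\Z_p/p^i\Z_p}\Big|\sum_{s\in A/p^t\Z_p}\psi_s\Big|^2.
\]

\begin{proposition}\label{prop:local}
We have $\int Q_{e,i}(\psi)\ll\|\psi\|_2^2$ and
\[
\|Q_{e,i}(\psi)-1\|_2^2\ll_ep^{-i}+\|\rho-1\|_*^2.
\]
\end{proposition}

\subsection{Orthogonality}

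\begin{lemma}\label{lem:orth}
\leavevmode
\begin{enumerate}
\item If $\langle\psi_s,\psi_{s'}\rangle\ne0$, then $s\equiv s'\pmod{p^{t-3}}$.
\item Suppose $s_1\not\equiv s_3\pmod{p^{t-5}}$. Then $\int\psi_{s_1}\psi_{s_2}\overline{\psi_{s_3}\psi_{s_4}}$ vanishes for all but $O(1)$ pairs $(s_2,s_4)$ modulo $p^t$.
\item Suppose $t-5\le\nu(s)<t$. Then $w:=\psi\overline{\psi_s}$ is invariant under $a(1+p^{11}\Z_p)$, and $\E_jw=0$ for $j\le t-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x=x(s):=2s/(1-s^2)$ and $y=y(s):=1+sx$. Then $y^2-x^2=1$, and $s\mapsto x/2$ is an isometry. For $\alpha,\beta\in p^2\Z_p$, put $g(\alpha,\beta):=\mat{1-\alpha}{-\beta}{\beta}{1+\alpha}$. A direct calculation gives
\[
r(s)^{-1}g(\alpha,\beta)r(s)=g(\alpha y+\beta x,\ \alpha x+\beta y).
\]
Since $2t\ge N$, the map $z\mapsto\omega(1+z)$ is an additive character of $p^t\Z_p$. The equivariance of $\psi$ yields
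\begin{align}
g(0,\beta)\psi_s&=\omega(1+2\beta x)\,\psi_s&&(\beta\in p^t\Z_p),\label{eq:char1}\\
g(\alpha,0)\psi_s&=\omega\Big(\frac{1+\alpha}{1-\alpha}\Big)\,\omega\Big(1+\frac{2\alpha(y-1)}{1-\alpha^2}\Big)\psi_s&&(\alpha s\in p^t\Z_p).\label{eq:char2}
\end{align}
Assertion (1) follows from \eqref{eq:char1}, because $N-t\ge t-1$.

For (2), translate so that $s_1=0$, and suppose that the integral is nonzero. Write $x_k:=x(s_k)$ and $y_k:=y(s_k)$. By \eqref{eq:char1},
\begin{equation}\label{eq:linear}
x_2\equiv x_3+x_4\pmod{p^{t-2}}.
\end{equation}
Put $l:=\min(\nu(s_3),\nu(s_4))<t-5$. Then $s_2\in p^l\Z_p$ as well. Applying \eqref{eq:char2} with $\alpha\in p^{t-l}\Z_p$ gives
\[
y_2\equiv y_3+y_4-1\pmod{p^{t+l-2}}.
\]
Substituting both congruences into $y_2^2-x_2^2=1$, we obtain
\[
2x_3x_4(s_3s_4-1)\equiv0\pmod{p^{t+l-2}}.
\]
Hence $\max(\nu(s_3),\nu(s_4))\ge t-5$. This forces $\nu(s_4)\ge t-5$, and then \eqref{eq:linear} leaves $O(1)$ choices for $s_2$.

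The invariance in (3) follows from \eqref{eq:char2} with $\alpha\in p^{10}\Z_p$. For $b\in p^{M-t}\Z_p$, we have
\[
r(s)^{-1}n(b)r(s)=1+\frac b{1-s^2}\mat s1{-s^2}{-s}\in K_{I_0}.
\]
So $n(b)$ fixes $\psi$ and multiplies $\psi_s$ by $\omega^2(1-bs/(1-s^2))$. This character of $b$ is nontrivial, since $\nu(s)<t$. As $M-t\ge t-2$, the vanishing in (3) follows.
\end{proof}

\subsection{Averaged correlations}

\begin{lemma}\label{lem:corr}
Let $w\in L^2(\X)$ be invariant under $a(1+p^{11}\Z_p)$. For $i\ge2$,
\[
\Big|\int_{p^i\Z_p}\langle r(s)w,w\rangle\,ds\Big|\ll\sum_{j\ge i}p^{-j}\|\E_jw\|_2^2.
\]
\end{lemma}

\begin{proof}
Put $V:=1+p^{11}\Z_p$. Fix a nonzero $s_0\in p^i\Z_p$, and put $j:=\nu(2s_0)+11$. Consider the matrices
\[
g=\mat\alpha{s_0\beta}{s_0\gamma}\delta\qquad(\alpha,\beta,\gamma,\delta\in V).
\]
By the invariance of $w$, the coefficient $\langle gw,w\rangle$ depends only on $\beta\gamma/\alpha\delta$.

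This ratio is uniformly distributed on $1+2p^{11}\Z_p$ when $g=r(s)$ and $s$ is uniform in $s_0V$. It has the same distribution when $g$ is uniform in $r(s_0)K(j)$. Since $K(j)$ is normal in $K$, the mean of $\langle r(s)w,w\rangle$ on $s_0V$ equals $\langle r(s_0)\E_jw,\E_jw\rangle$. Its modulus is at most $\|\E_jw\|_2^2$. Now sum over the cosets $s_0V$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
The first assertion follows from Lemma \ref{lem:orth}(1). For the second, expand $Q_{e,i}(\psi)$ as a sum of terms $p^{e-t}\psi_s\overline{\psi_{s'}}$ with $s\equiv s'\pmod{p^i}$. We treat three ranges.

The terms with $s=s'$ sum to the mean of $r(s)\rho$ over $p^e\Z_p$. By Lemma \ref{lem:corr} with $w=\rho-1$, the squared distance from this mean to $1$ is $O_e(\|\rho-1\|_*^2)$.

The terms with $t-5\le\nu(s-s')<t$ sum to $O(1)$ means of $r(s)w$ over $p^e\Z_p$, with $w$ as in Lemma \ref{lem:orth}(3). By Lemma \ref{lem:corr}, each of these has squared norm
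\[
\ll_ep^{-t}\|w\|_2^2\le p^{-t}\|\rho\|_2^2=p^{-t}\|\E_t\rho\|_2^2.
\]

By Lemma \ref{lem:orth}(2), each remaining term is orthogonal to all but $O(1)$ of the others. Their sum therefore has squared norm
\[
\ll_ep^{-2t}\sum_{s\equiv s'\ (p^i)}\int|\psi_s\psi_{s'}|^2\ll\int_{p^i\Z_p}\langle r(s)\rho,\rho\rangle\,ds\ll\sum_{j\ge i}p^{-j}\|\E_j\rho\|_2^2.
\]
The last sum is $O(p^{-i}+\|\rho-1\|_*^2)$, and it also bounds the contribution of the second range.\qed

\section{Completion of the proof}\label{sec:completion}
We now prove Theorem \ref{thm:general}, which contains Theorem \ref{thm:main}. Let $\varphi$ be as in its statement, with $N$ large. Choose the isometry in \S\ref{sec:ps} so that $\varphi$ is the image of $c_p\,\omega1_{\Z_p^\times}$, where $c_p:=(1-1/p)^{-1/2}$. For a compact open set $A\subseteq\Z_p^\times$, let $\varphi_A$ be the image of $c_p\,\omega1_A$.

\subsection{Square functions}
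Put $V_i:=1+2p^i\Z_p$ and $g_0:=\mat11{-1}1$. Let $\psi=\psi^{(t)}$ again be the microlocal lift.

We have $(x-1)/(x+1)\in p^t\Z_p$ exactly when $x\in V_t$. In that case $(x+1)^2\in4x(1+p^{2t}\Z_p)$. By \eqref{eq:model}, it follows that $\varphi_{V_t}$ is a multiple of $g_0\psi$. Moreover,
\[
a(u)\varphi_A=\varphi_{u^{-1}A},\qquad a(u)g_0=g_0\,r\Big(\frac{u-1}{u+1}\Big).
\]
Thus, for $2\le e\le i\le t-5$ and any coset $C$ of $V_e$ in $\Z_p^\times$, the function
\[
\|\varphi_C\|_2^{-2}\sum_{A\in C/V_i}|\varphi_A|^2
\]
is a translate of $Q_{e,i}(\psi)$.

Let $\mathcal G$ be as in Proposition \ref{prop:good}. At each point of $\X$, the quantity $Q_{e,i}(\psi)^{1/2}$ is a seminorm in $\psi$. Propositions \ref{prop:good} and \ref{prop:local} therefore give
\begin{equation}\label{eq:Q}
\big\|Q_{e,i}(\psi)^{1/2}-Q_{e,i}(1_{\mathcal G}\psi)^{1/2}\big\|_2^2\ll\kappa,\qquad\|Q_{e,i}(1_{\mathcal G}\psi)-1\|_2^2\ll_ep^{-i}+\kappa.
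\end{equation}
By Cauchy--Schwarz,
\begin{equation}\label{eq:square}
\Big\|\sum_{A\in C/V_i}|\varphi_A|^2-\|\varphi_C\|_2^2\Big\|_1\ll_ep^{-i/2}+\kappa^{1/2}.
\end{equation}

\subsection{The upper bounds}
Take $e=i=2$ in \eqref{eq:Q}. We see that each $|\varphi_C|$ lies within $O(\kappa^{1/2})$ in $L^2$ of a function with bounded $L^4$-norm. Since $\varphi$ is a sum of $O(1)$ such $\varphi_C$, H\"older's inequality gives \eqref{eq:deloc}.

Let $1\le l\le N/2$, and write $\varphi_\theta:=\varphi_{\theta+p^l\Z_p}$ for $\theta\in(\Z/p^l)^\times$. By \eqref{eq:model},
\begin{equation}\label{eq:waves}
\mat abcd\varphi_\theta=\omega(1+b\theta+c/\theta)\,\varphi_\theta\qquad\text{if }\mat abcd\equiv1\pmod{p^{N-l}}.
\end{equation}
These characters of $K(N-l)$ are distinct, so
\begin{equation}\label{eq:average}
\E_{N-l}|\varphi|^2=\sum_\theta|\varphi_\theta|^2.
\end{equation}
For $n\ge1$ we have $2\Delta_n(\varphi)=\|\E_n|\varphi|^2-1\|_1$. So \eqref{eq:average} and \eqref{eq:square}, with $e=2$ and $i=N-n-\nu(2)$, give \eqref{eq:rate} whenever $2\le i\le t-5$. For larger $n$ the estimate is trivial. For smaller $n$ it follows from the case $i=t-5$, because $\Delta_n$ increases with $n$.

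In particular, $\Delta_{n_N}(\varphi_N)\to0$ if $N-n_N\to\infty$.

\subsection{Failure at the Planck scale}
Suppose that $\Delta_n(\varphi)\to0$ along a sequence on which $N-n$ is bounded. By monotonicity, we may assume that $n=N-i$ for a fixed $i\ge2$.

Choose three distinct classes $C_1,C_2,C_3$ modulo $p^{i+2}$ inside $1+p^i\Z_p$. Fix a large integer $k$, and put $l:=k+i+3$. With $\varphi_\theta$ defined modulo $p^l$ as above, \eqref{eq:average} gives
\[
\E_n|\varphi|^2=\sum_{\theta\equiv\theta'\ (p^i)}\varphi_\theta\overline{\varphi_{\theta'}}.
\]
By \eqref{eq:waves}, each term transforms under $K(N-l)$ by a character. Specifying this character is equivalent to specifying $\theta-\theta'$ and $1/\theta-1/\theta'$ modulo $p^l$. If $\nu(\theta-\theta')\le i+1$, these determine $\theta\theta'$ modulo $p^{k+2}$. They then determine $(\theta,\theta')$ modulo $p^k$, up to replacing it by $(-\theta',-\theta)$.

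Let $A_1,A_2,A_3$ be classes modulo $p^k$ inside $C_1,C_2,C_3$, respectively. For $j\ne j'$, we have just seen that
\[
\varphi_{A_j}\overline{\varphi_{A_{j'}}}+\varphi_{-A_{j'}}\overline{\varphi_{-A_j}}
\]
is a sum of boundedly many $K(N-l)$-isotypic components of $\E_n|\varphi|^2-1$. It therefore tends to $0$ in $L^1$, and hence in measure.

Move the second term to the other side, and multiply the three relations with $(j,j')=(1,2),(2,3),(3,1)$. All the $\varphi_A$ are bounded in $L^2$, so we obtain
\[
|\varphi_{A_1}\varphi_{A_2}\varphi_{A_3}|^2+|\varphi_{-A_1}\varphi_{-A_2}\varphi_{-A_3}|^2\to0\quad\text{in measure}.
\]
Summing over the $A_j$ shows that
\[
\prod_{j=1}^3\ \sum_{A\in C_j/p^k\Z_p}|\varphi_A|^2\to0\quad\text{in measure}.
\]
But by \eqref{eq:square}, each factor lies within $O_i(p^{-k/2})+o(1)$ in $L^1$ of the positive constant $c_p^2p^{-i-2}$. For large $k$ this is a contradiction.\qed

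\end{document}
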